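\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Alg}{\mathcal{A}}
\DeclareMathOperator{\wh}{Wh}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\cs}{cs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{claim}{Claim}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Whitehead doubles of homotopically trivial links]{Whitehead doubles of homotopically trivial links\\ need not be freely slice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
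We construct a homotopically trivial link of six components whose Whitehead double is not freely topologically slice. This disproves the conjecture that a Whitehead double is freely slice exactly when the original link is homotopically trivial. It follows that the trivial$^+$ hypothesis in the slicing theorems of Freedman--Teichner and Cha--Kim--Powell cannot be weakened to homotopy triviality. It also follows that the $\pi_1$-null surgery theorem does not extend to kernels whose components have cyclic image in the fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

The question of which $4$-dimensional surgery problems can be solved takes its most concrete form for Whitehead doubles. Let $L\subset S^3$ be a link with vanishing linking numbers, and let $\wh(L)$ be its untwisted Whitehead double, with clasps of arbitrary signs. This is a good boundary link, so it determines an unobstructed surgery problem with free fundamental group. The problem has a solution exactly when $\wh(L)$ is \emph{freely slice}, meaning that it bounds disjoint locally flat disks in $D^4$ whose complement has fundamental group freely generated by meridians.

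Freedman and Teichner \cite{FT} proved that $\wh(L)$ is freely slice when $L$ is \emph{homotopically trivial}$^+$, that is, when $L$ together with a parallel copy of any one component is homotopically trivial. The parallel copy was expected to be unnecessary.

\begin{conjecture}[see {\cite[Conjecture 1.1]{CFT}}]
$\wh(L)$ is freely slice if and only if $L$ is homotopically trivial.
\end{conjecture}

There was a good reason to believe the ``if'' direction. For homotopically trivial $L$ the surgery kernel falls into disjoint parts, each of which sees only a cyclic subgroup of the free group, and surgery works over cyclic groups.

The distinction between trivial and trivial$^+$ has remained central. Cha, Kim and Powell \cite{CKP} extended the theorem of \cite{FT} to all good boundary links with a trivial$^+$ good basis. Freedman and Krushkal \cite{FK} found Seifert surfaces with a homotopically trivial Lagrangian for a family of links universal for surgery. The Seifert matrices in their bases are more general than those of \cite{CKP}, and they left open whether the gap between the two conditions is real.

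Recent preprints of OpenAI \cite{O1, O2} disprove the unrestricted disk embedding conjecture, with applications to aspherical manifolds in \cite{O3, O4}. Their examples are built from long lists of triple commutator relations, and they do not address the conjecture above.

In Theorem \ref{main} we show that the ``if'' direction is false. The proof is in the spirit of the $A$-$B$ slice program \cite{F, FL}. We cut a hypothetical slice complement along $3$-manifolds and show that every cut has a side which is \emph{robust}, a word borrowed from \cite{K}. Roughly, this side obstructs as a slice disk would. Since $L$ is homotopically trivial, it is possible to choose one robust side for each cut, so there is no contradiction yet. For our link, however, a count shows that such a choice has no slack. On the other hand, if the fundamental group is free, then in a finite cover the cuts can be moved off a collection of null-homotopies. This produces a piece with no robust sides at all, which the count forbids.

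The analytic framework is due to \cite{O1, O2}. It consists of Chern--Simons potentials of cuts, their replacement by algebraic functions, and differential forms on Frobenius kernels in positive characteristic. Assignments of edges to their endpoints are used in \cite{O4}. We prove the parts of this framework that we need, and no theorem of these preprints is assumed. The additional ingredients are a weight filtration which makes robustness a property of a single cut, the use of null-homotopies in a finite cover, and the link itself. Freeness of the fundamental group is essential to the argument: we do not know whether our Whitehead double is slice with some other group.

Section \ref{results} constructs the link and deduces the theorem from three properties of robustness. Section \ref{potentials} develops the potentials, and Section \ref{robust section} defines robustness and proves the three properties.

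\section{Main results}\label{results}

\begin{theorem}\label{main}
For every choice of six clasp signs there is a homotopically trivial $6$-component link $L$ such that $\wh(L)$, formed with these signs, is not freely slice.
\end{theorem}

We write $G_r$ for the $r$th term of the lower central series of a group $G$. The indices of the components of $L$ are called \emph{colors}. The meridian and longitude of $L_a$ are $\mu_a$ and $\lambda_a$.

\subsection{The zero-framed surgery}

Let $Y$ be the zero-framed surgery on $\wh(L)$. It is the union of the exterior of $L$ and manifolds $Q_a$, each obtained from a solid torus by zero-framed surgery on the Whitehead curve.

The Whitehead link arises from the Borromean rings by $\pm1$ surgery on one component. Zero-framed surgery on the Borromean rings is $T^3$, with the three coordinate circles as cores. Hence $Q_a$ is obtained from the torus bundle whose monodromy is a Dehn twist, by removing a curve that lies in a fiber and crosses the twisting curve once. The parallel of the removed curve in its fiber is glued to $\lambda_a$. Let $T_a$ be another fiber. Cutting $Q_a$ along $T_a$ gives $(\text{pair of pants})\times S^1$, with circle factor $\lambda_a$. The circle factors from the two sides of $T_a$ form a basis of $H_1(T_a)$.

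Let $E$ be $Y$ cut along all the $T_a$. Its boundary tori will be called \emph{ports}; there are two of each color. On a port $p$, let $\lambda_p$ be the circle factor, and let $m_p$ be the circle factor coming from the other side of the torus. Choose the pair of pants of color $a$ so that two of its boundary curves are the $m_p$. The third is then $\mu_a\lambda_a^{n_a}$, where the integer $n_a$ (in fact $\pm2$) depends only on the sign of the clasp. The curves $m_p$ form a basis of $H_1(E)$, and each $\lambda_p$ is null-homologous in $E$.

For a set $S$ of ports put
\begin{equation}\label{slopes}
\gamma_p=\lambda_p\quad (p\in S),\qquad \gamma_p=m_p\quad (p\notin S),
\end{equation}
and let $E(S)$ be the Dehn filling of $E$ along all the $\gamma_p$. We call $S$ \emph{free} if every quotient $\pi_1E(S)/(\pi_1E(S))_r$ is free nilpotent on the $m_p$, $p\in S$. A set with one element is free, since then $H_1(E(S))\cong\mathbb Z$.

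\subsection{The link}

Divide the colors $1,\dots,6$ into three pairs of \emph{partners}. Take six disjoint round disks in a plane. Let $K_a$ be the boundary of the $a$th disk, and let $K_a'$ be a smaller concentric circle with the parallel orientation. Let $V_a$ be a thin solid torus around the annulus between $K_a$ and $K_a'$.

Let $J$ be the pure braid on four strands whose third strand runs along the word $[x_1,[x_2,x_4]]$ in the meridians of the others. Deleting any strand makes $J$ trivial. Modulo the fourth term of the lower central series, the longitudes of its third and fourth strands are $[x_1,[x_2,x_4]]^{\pm1}$ and $[x_2,[x_1,x_3]]^{\pm1}$.

For each color $a$ and each pair of partners $\{b,c\}$ not containing $a$, choose four circles, called \emph{leaves}. Two \emph{simple} leaves are meridians of $K_a$. Two \emph{double} leaves are meridians of $V_b$ and $V_c$. Join the four leaves by a tree that misses the planar disks, the solid tori and the interiors of the disks spanning the leaves. Thickening gives a genus four handlebody, and we make the twelve handlebodies disjoint.

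For each handlebody, tie the strands passing through its leaves into $J$, with zero framing, the simple leaves corresponding to the first two strands. This is infection by a string link \cite{CFT}. In the link exterior it replaces the handlebody by the exterior of $J$. The leaves become the meridians of $J$, and the meridians of the leaves become the longitudes of $J$.

Each copy of $J$ can be undone by self-crossings of $K_a$. Indeed, once strands $2,3,4$ are straightened, strand $1$ can be homotoped to a straight arc in the complement of strands $3$ and $4$. In particular the curves $K_a'$ still form an unlink. Perform $-1/n_a$ surgery on each $K_a'$. The result is $S^3$, and we define $L$ to be the image of $K_1\cup\dots\cup K_6$. The homotopy just described misses the $K'_a$, so \emph{$L$ is homotopically trivial}.

\begin{claim}\label{words}
Let $i,k$ be distinct colors that are not partners, and let $j$ be the partner of $k$. Let $S=\{p_1,p_2,p_3\}$ consist of both ports $p_1,p_2$ of color $i$ and a port $p_3$ of color $k$. Then $S$ is free, and for either port $q$ of color $j$,
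\[
\lambda_q\equiv[m_{p_1}m_{p_2},[m_{p_1}m_{p_2},m_{p_3}]]^{\pm1}\pmod{(\pi_1E(S))_4}.
\]
\end{claim}

\begin{proof}
Let $G$ be the group of $L_i\cup L_k$ in the homology sphere obtained by $1/n_b$ surgery on all $L_b$, $b\neq i,k$. Then $\pi_1E(S)$ is obtained from $G$ by killing $\lambda_i,\lambda_k$ and adjoining generators subject to $m_{p_1}m_{p_2}=\mu_i$ and $m_{p_3}=\mu_k$. By Milnor's presentation of the nilpotent quotients of a link group \cite{M}, it suffices to show that $\lambda_i,\lambda_k\in\bigcap_rG_r$ and that $\lambda_j\equiv[\mu_i,[\mu_i,\mu_k]]^{\pm1}$ modulo $G_4$.

Let $N\subset G$ be the normal closure of the double leaves of colors other than $i,k$. A longitude of $J$ is null-homologous, and it lies in the normal closure of the meridian $x$ of any other strand. So it is a product of conjugates of commutators with $x$. Therefore the meridian of a leaf lies in $[N,G]$ whenever another leaf of its handlebody lies in $N$. Since $i,k$ are not partners, this applies to all simple leaves and to the double leaves of colors $i$ and $k$.

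Modulo $[N,G]$ we may thus fill the simple leaves back in. This restores $V_b\setminus(K_b\cup K_b')$, which is a pair of pants times a circle. For $b\ne i,k$ the two surgery relations make the meridian of $V_b$ equal to $\lambda_b^{-n_b}\lambda_b^{n_b}=1$. Hence $N=[N,G]$, and $N\subset\bigcap_rG_r$.

Now work modulo $N$. The disk bounded by $K_b'$ shows that $\lambda_b$ is a product of conjugates of the meridians of the double leaves of color $b$. So $\lambda_i=\lambda_k=1$, and the meridian of $V_k$ is $\mu_k$. Modulo $G_4$, the longitude $\lambda_j$ is the product of the elements $[\mu_a,[\mu_a,\mu_k]]^{\pm1}$ over $a\neq j,k$. For $a\neq i$ we have $\mu_a\in G_2$, so only the factor $a=i$ remains.
\end{proof}

\subsection{Cutting the slice complement}

\begin{claim}\label{cuts}
Suppose that $\wh(L)$ is freely slice. Then a finite cover $M$ of the slice complement is divided by disjoint, connected, bicollared $3$-manifolds (\emph{cuts}) into connected \emph{pieces}, with the following properties.
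\begin{enumerate}
\item The map from $M$ to the dual graph is a homotopy equivalence.
\item The boundary of each piece is a copy of $E$ together with one cut $\Sigma_p$ for each port $p$, and $\partial\Sigma_p=p$. The ports $p,\bar p$ on the two sides of a cut have the same color, and $m_p=\lambda_{\bar p}^{\pm1}$.
\item There is a piece in which all the curves $m_p$ are null-homotopic.
\end{enumerate}
\end{claim}

\begin{proof}
Let $M_0$ be the slice complement, so that $\partial M_0=Y$. Thin collars of the tori $T_a$ define a map from $Y$ to a wedge of six circles, with fundamental group $F$. It is onto on $\pi_1$ and an isomorphism on $H_1$. By Stallings' theorem \cite{S}, its kernel on $\pi_1$ is $\bigcap_r(\pi_1Y)_r$. Free groups are residually nilpotent and Hopfian, so the surjection $\pi_1Y\to\pi_1M_0$ induces an isomorphism $F\cong\pi_1M_0$, and the map extends over $M_0$.

The kernel of $\pi_1Y\to F$ is perfect because $\wh(L)$ is a good boundary link. Duality then shows that $H_3(M_0;\mathbb ZF)=0$ and that the intersection form on $\pi_2M_0$ is nonsingular. So $\pi_2M_0$ is free, of rank $b_2(M_0)=0$, and $M_0$ is aspherical.

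In the universal cover take a copy of $E$, with the collars removed, together with null-homotopies of its curves $m_p$ whose interiors miss the boundary. The union $Z$ is compact and connected. As $F$ is residually finite, $Z$ embeds in a finite cover $M$. Let $\Gamma$ be the corresponding cover of the wedge of circles. The restriction of $M\to\Gamma$ to $Z$ factors through a tree. We may therefore homotope the map, relative to $\partial M$, so that it sends $Z$ to a vertex.

Make the map transverse to the midpoints of the edges \cite[Section 9.5]{FQ}, by a perturbation so small that the preimages miss $Z$. From each preimage keep only the component containing its boundary torus. Every complementary region contains a copy of $E$, so the dual graph is obtained from $\Gamma$ by identifying vertices. Its fundamental group is a quotient of $\pi_1M\cong\pi_1\Gamma$, so no identifications occur. This gives (1) and (2). The piece containing $Z$ satisfies (3).
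\end{proof}

From now on, ``port'' refers to a port of a piece of $M$. The next statement is proved in Sections \ref{potentials} and \ref{robust section}.

\begin{proposition}\label{robust}
Given a decomposition as in Claim \ref{cuts}, some ports can be designated \emph{robust} so that the following hold.
\begin{enumerate}
\item[(R1)] For every cut, at least one of $p,\bar p$ is robust.
\item[(R2)] If $m_p$ is null-homotopic in the piece of $p$, then $p$ is not robust.
\item[(R3)] If $S$ and $q$ are ports of one piece as in Claim \ref{words}, and all three ports of $S$ are robust, then $\bar q$ is robust.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\wh(L)$ is freely slice. Fix a piece. Let $r_a$ be the number of its robust ports of color $a$, and let $c_a$ be the number of its ports $p$ of color $a$ for which $\bar p$ is not robust. By (R1), $c_a\le r_a\le2$. Define the \emph{excess} of the color $a$ to be $c_a+r_a-2$. Summed over all colors and pieces, both $c_a$ and $2-r_a$ count the non-robust ports. So the total excess is zero.

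We show that every piece has excess at most zero. By (R3), if $j,k$ are partners and $i\neq j,k$, then
\begin{equation}\label{rule}
r_i=2\ \text{ and }\ r_k\geq1\quad\Longrightarrow\quad c_j=0.
\end{equation}
Suppose that some pair of partners has positive excess. It contains a color $d$ with $r_d=2$ and $c_d\geq1$, and the partner of $d$ has $r\ge1$. Taking $j=d$ in \eqref{rule} shows that the other four colors have $r\le1$.

Consider one of the other two pairs. If one of its colors has $r=0$, the pair has excess at most $-2$. If both have $r=1$, then \eqref{rule} with $i=d$ shows that both have $c=0$, and the excess is $-2$. The pair containing $d$ has excess at most $4$. So the excess of the piece is at most $4-2-2=0$.

By (R2), the piece in Claim \ref{cuts}(3) has no robust ports, and its excess is $-12$. This is a contradiction.
\end{proof}

\subsection{Trivial Lagrangians and cyclic kernels}

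The usual genus one Seifert surfaces of $\wh(L)$ have a symplectic basis $\{a_i,b_i\}$ whose Seifert matrix is a direct sum of blocks $\left(\begin{smallmatrix}0&\pm1\\0&0\end{smallmatrix}\right)$, and in which the curves $b_i$ form the link $L$. This gives the following; compare \cite[Section 7]{CKP} and \cite{FK}.

\begin{corollary}
A link with a good basis whose Lagrangian is homotopically trivial need not be freely slice.
\end{corollary}

The surgery problem for $\wh(L)$ is obtained from $D^4$ by attaching round $1$-handles along the push-offs $b_i^\pm$ and $2$-handles along the $a_i$; see \cite[Section 2]{FK}. Its kernel is represented by pairs of spheres, made from these handles and from null-homotopies of $a_i,b_i^\pm$. These curves lie in a tubular neighborhood of $L_i$. So the null-homotopies can be taken near disjoint immersed disks bounded by the components of $L$. The pairs are then disjoint, and a loop in the $i$th pair can pass over only the $i$th round handle.

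\begin{corollary}
There is an unobstructed $4$-dimensional surgery problem with no solution, whose kernel is represented by disjoint pairs of immersed spheres, each pair having cyclic image in the fundamental group.
\end{corollary}

By contrast, the problem is solvable when the image is trivial \cite[Theorem 6.1]{FQ}.

\section{Potentials}\label{potentials}

The constructions of this section, apart from the weights, are versions of those in \cite{O1,O2}. Homology has rational coefficients.

\subsection{Charts}

Let $\g=\mathfrak{sl}_2(\C)$, identified with $\C^3$ by a basis orthonormal for the trace form. The function $c(g)=(g-g^{-1})/2\in\g$ is a coordinate on $SL_2$ near $1$, and it is equivariant under conjugation.

Let $X$ be a connected space of finite homotopy type, and choose loops forming a basis of $H_1(X)$. Evaluating $c$ on these loops identifies the completed local ring of the scheme $\mathrm{Hom}(\pi_1X,SL_2)$ at the trivial representation with $R/I$. Here $R=\C[[z]]$ has three variables for each loop, $\m$ is its maximal ideal, and $I\subset\m^2$. We call $(R,I)$ a \emph{chart} for $X$, and write $\rho$ for the universal representation over $R/I$.

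Let $\Alg\subset R$ be the henselian ring of algebraic power series. The coordinate map is unramified at the trivial representation. So $I$ is generated by algebraic series, and $c(\rho(\gamma))$ is represented by algebraic series for every loop $\gamma$. The extension $\Alg\subset R$ is faithfully flat. In particular $R/\Alg$ is a flat $\Alg$-module, and ideal memberships among algebraic series hold with algebraic coefficients.

For an ideal $I'$ with $\m I\subset I'\subset I$, the obstruction to lifting $\rho$ to $R/I'$ is a natural class
\begin{equation}\label{obstruction}
o\in H^2(X;\g)\otimes I/I', \qquad\text{and}\qquad o=0\ \Longrightarrow\ I'=I.
\end{equation}
Indeed, a lift would give a section of the ring map $R/I'\to R/I$. The section is onto because $I\subset\m^2$.

\subsection{The Chern--Simons class}

Replace $X$ by a smooth manifold of the same homotopy type. The representation $\rho$ is the holonomy of a flat connection with coefficients in $\m/I$, unique up to gauge transformations $\exp\xi$ \cite{GM}. Lift it to a $\mathfrak{gl}_2$-valued connection $A$ with coefficients in $\m$. The curvature $F_A$ has coefficients in $I$. The form
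\[
\tr\left(\tfrac12A\wedge dA+\tfrac13A\wedge A\wedge A\right)
\]
has differential $\frac12\tr(F_A\wedge F_A)$, so it defines a class $\cs(\rho)\in H^3(X;R/I^2)$.

Two choices of $A$ differ by a gauge transformation $\exp\xi$ and a form with coefficients in $I$. They are therefore joined by a connection on $X\times[0,1]$ whose curvature has coefficients in $I$, and they give the same class. The construction applies to any representation over a quotient of a power series ring that is trivial modulo $\m$. It is natural in the space and in the pair $(R,I)$, and it is invariant under conjugation.

For a closed oriented $3$-manifold $N$, a \emph{potential} is a series $f\in R$ that represents $\langle\cs(\rho),[N]\rangle$.

\begin{claim}\label{closed}
Every potential lies in $\m^3$, and its partial derivatives generate $I$. There is an algebraic potential.
\end{claim}

\begin{proof}
Changing $f$ by an element of $I^2$ changes its derivatives by elements of $\m I$. So for the first statement we may take $f$ to be the Chern--Simons integral of a $\g$-valued connection $A$. Then
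\begin{equation}\label{variation}
\frac{\partial f}{\partial z_\alpha}=\int_N\tr\Bigl(F_A\wedge\frac{\partial A}{\partial z_\alpha}\Bigr)\in I.
\end{equation}
Let $I'$ be generated by $\m I$ and these derivatives. Modulo $I'$ the form $F_A$ represents the class $o$. At the origin the forms $\partial A/\partial z_\alpha$ represent a basis of $H^1(N;\g)$. By Poincar\'e duality $o=0$, so $I'=I$. Nakayama's lemma gives the first statement.

For the second, we first find a potential whose derivatives lie in $\Alg+I^n$ for every $n$. Describe $\rho$ by constant transition functions on a finite good cover of $N$, and lift them to matrices $g_{uv}$ over $\Alg$ that are congruent to $1$ modulo $\m$. Choose functions $\chi_u$ subordinate to the cover with $\sum\chi_u^2=1$. The block matrix $(\chi_u\chi_vg_{uv})$ is idempotent modulo $I$. Iterating $P\mapsto3P^2-2P^3$ gives an idempotent $P$. Modulo any power of $I$, it is a finite sum of smooth matrix functions multiplied by algebraic series.

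The connection $P\,d$ on the image of $P$ is flat modulo $I$, with holonomy $\rho$. In a trivialization, its Chern--Simons integral $f$ is a potential. The transgression formula gives
\[
df=\pm\tfrac12\int_N\tr\bigl(P\,(\mathbf dP)^4\bigr),
\]
where $\mathbf d$ is the exterior derivative in both $N$ and $z$. So the derivatives of $f$ have the required form.

Now let $\mathfrak q\subset\Alg$ be a primary component of $(I\cap\Alg)^2$, with radical $\mathfrak p$, and choose $n$ with $\mathfrak p^n\subset\mathfrak q$. A power series without constant term lies in the radical of its Jacobian ideal, and $\mathfrak pR$ is radical because $\Alg$ is excellent. Hence $f\in\mathfrak pR$.

After inverting some $t\in\Alg\setminus\mathfrak p$, the Jacobian criterion provides generators $x_i$ of $\mathfrak p$ and algebraic vector fields $D_i$ with $D_ix_j=\delta_{ij}$. Put $\theta=\sum x_iD_i$. The operator $\theta-j$ maps $\mathfrak p^jR[1/t]$ into $\mathfrak p^{j+1}R[1/t]$, so
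\[
\prod_{j=1}^{n-1}(1-\theta/j)\,f\in\mathfrak p^nR[1/t].
\]
The space $\Alg[1/t]+\mathfrak p^nR[1/t]$ contains $\theta f$ and is preserved by $\theta$. It therefore contains $f$. Thus a power of $t$ kills the image of $f$ in $(R/\Alg)\otimes_\Alg\Alg/\mathfrak q$, and by flatness this image is zero. Since $\Alg/(I\cap\Alg)^2$ embeds in $\bigoplus_{\mathfrak q}\Alg/\mathfrak q$, flatness again gives $f\in\Alg+I^2$.
\end{proof}

\subsection{Coordinates on a cut}

The universal cover of $M$ is contractible, and it is a tree of copies of the pieces. Let $p$ be a port of a piece $W$, with cut $\Sigma$. A lift of $\Sigma$ divides the cover into two sides, one of which begins with $W$. Let $B_p^r\subset H_1(\Sigma)$ consist of the classes that vanish in the union of the first $r$ layers of pieces on that side. Put $B^0_p=0$ and $B_p=\bigcup_rB_p^r$.

Apply the Mayer--Vietoris sequence to the two sides of $\Sigma$, then to $W$ and its complement in the cover, and then to the first $r$ layers. This gives
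\begin{equation}\label{splitting}
H_1(\Sigma)=B_p\oplus B_{\bar p},\qquad H_1(W)=\bigoplus_qB_{\bar q},\qquad \operatorname{im}\bigl(B_p^r\to H_1(W)\bigr)\subset\bigoplus_qB_{\bar q}^{r-1},
\end{equation}
where $q$ runs over the ports of $W$.

We have $\lambda_p\in B_p^1$ and $\lambda_{\bar p}\in B_{\bar p}^1$. These two classes span the image of $H_1(\partial\Sigma)$, which is one-dimensional. So exactly one of them vanishes in $H_1(\Sigma)$. Call that curve $a$ and the other $b$.

Choose loops, based on $\partial\Sigma$ and including $b$, that form bases of $B_p$ and $B_{\bar p}$ adapted to the filtrations. The \emph{depth} of a loop is the first $r$ at which it appears. These loops give a chart for the Dehn filling $\Sigma(a)$. Omitting $b$ gives a chart for $\Sigma(b)$. As seen from the port $p$, the variables of loops in $B_p$ are called \emph{$x$-variables}, and those of loops in $B_{\bar p}$ are called \emph{$y$-variables}. The two kinds are exchanged when $p$ is replaced by $\bar p$.

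Give every variable of every cut a \emph{weight} in the interval $(1,2)$. Choose the weights linearly independent over $\Q$, and so that a variable of greater depth always has smaller weight.

\begin{claim}\label{pair}
Let $s$ be the three variables of $b$, and let $z$ be the others. There is an algebraic potential $f(z,s)$ for $\Sigma(a)$ such that $f(z,0)$ is a potential for $\Sigma(b)$, and $\nabla_sf(z,0)$ represents $\pm c(\rho(a))$ in the chart of $\Sigma(b)$.
\end{claim}

\begin{proof}
Let $I_\Sigma\subset\C[[z,s]]$ be the ideal of $\Sigma$, and let $h$ be an algebraic representative of $c(\rho(a))$. The ideals of the two fillings are $I_a=I_\Sigma+(h)$ and $I_b=I_\Sigma|_{s=0}$. Let $\eta$ and $\sigma$ be the logarithms of the elements of $SL_2$ with coordinates $h$ and $s$. Thus $\eta-h\in(h)^3$ and $\sigma-s\in(s)^3$.

Choose a connection on $\Sigma$, flat modulo $I_\Sigma$ with holonomy $\rho$, that equals $\eta\,d\theta_a+\sigma\,d\theta_b$ near the boundary torus. Extend it over the solid torus of $\Sigma(a)$ by $\chi\eta\,d\theta_a+\sigma\,d\theta_b$, where $\chi$ is a radial cutoff vanishing near the core. Its Chern--Simons integral $f^0$ is a potential for $\Sigma(a)$.

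At $s=0$ the connection extends flatly over the other solid torus, and neither solid torus contributes to the integral. So $f^0(z,0)$ is a potential for $\Sigma(b)$. In \eqref{variation}, the part over $\Sigma$ lies in $I_\Sigma$, and the solid torus contributes $\pm\tr(\eta\,d\sigma)$ to $df^0$. Hence $\nabla_sf^0(z,0)\equiv\pm\eta$ modulo $I_b$. It follows that $f^1=f^0\mp\tr((\eta-h)s)$ has all the required properties except algebraicity.

By Claim \ref{closed}, applied to both fillings, $f^1$ is congruent to an algebraic series modulo $I_a^2$, and also modulo $(I_b+(s))^2$. Since $R/\Alg$ is flat, it is congruent to an algebraic series $f$ modulo the intersection of these two ideals. This $f$ works.
\end{proof}

Fix these potentials. For each port $p$ we now have a triple of algebraic functions $u_p=(u_p^\alpha)$ representing $c(\rho(m_p))$ in the chart of $\Sigma_p(\lambda_p)$. Up to sign, it is $s$ or $\nabla_sf(z,0)$.

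\subsection{A piece}

Let $W$ be a piece and $S$ a free set of its ports. Let $\Phi(x,y)$ be the sum of the potentials of the manifolds $\Sigma_p(\gamma_p)$, with $\gamma_p$ as in \eqref{slopes}. Each port has its own copy of the variables, and each potential is taken with the sign of the boundary orientation.

\begin{claim}\label{piece}
For any elements $g_p\in SL_2(\C)$, $p\in S$, there are algebraic series $\phi_x(y)$, one for each $x$-variable, with the following properties.
\begin{enumerate}
\item[(a)] Every monomial of $\phi_x$ has greater weight than $x$.
\item[(b)] $\Phi(\phi(y),y)=0$.
\item[(c)] Let $\mathcal J$ be the ideal generated by the series $x-\phi_x$ and the partial derivatives of $\Phi$. If $p\in S$ and $m_p$ is null-homotopic in $W$, then $u^\alpha_p\in\mathcal J$. If $S,q$ are as in Claim \ref{words}, then
\[
u_{\bar q}\equiv\Lambda(\Ad g_{p_1}u_{p_1},\Ad g_{p_2}u_{p_2},\Ad g_{p_3}u_{p_3})\pmod{\mathcal J}.
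\]
Here $\Lambda(v_1,v_2,v_3)$ is an algebraic series equal to $\pm[v_1+v_2,[v_1+v_2,v_3]]$ plus terms of degree at least four.
\end{enumerate}
\end{claim}

\begin{proof}
Let $X$ be $W$ with a solid torus glued to each port, killing $\gamma_p$. It contains the closed manifolds $\Sigma_p(\gamma_p)$ and $E(S)$, whose fundamental classes sum to zero in $H_3(X)$. By \eqref{splitting}, the loops of the $y$-variables form a basis of $H_1(X)$.

The closed manifolds also carry $H_2(X)$. Indeed, the cuts carry $H_2(W)$ because $H_2(M)=0$. Moreover each $\gamma_p$ is null-homologous in $E$ or in $\Sigma_p$, or else is one of the basis loops of $H_1(W)$.

Join the base points of the ports by paths in $E$. Restrict the universal representation $\rho$ of $\pi_1X$ to each $\Sigma_p(\gamma_p)$, and conjugate it by $g_p^{-1}$ if $p\in S$. The $y$-coordinates of these restrictions give a chart $(\C[[y]],I)$ for $X$. Let $\phi^0(y)$ be algebraic representatives of their $x$-coordinates, and put $\psi(y)=(\phi^0(y),y)$. By \eqref{splitting}, the linear part of $\phi^0_x$ involves only variables of smaller depth than $x$. Every nonlinear monomial has weight greater than $2$. So $\phi^0$ satisfies (a).

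Since $S$ is free, $E(S)$ has a chart with coordinates $c(\rho(m_p))$, $p\in S$, and with zero ideal. Its potential is therefore zero. Naturality of $\cs$ now gives $\Phi\circ\psi\in I^2$.

Let $e$ be the column vector $(\nabla\Phi)\circ\psi$, and put $I'=(e)+\m I\subset I$. By Claim \ref{closed}, the restriction of $\rho$ to each of the closed manifolds lifts to $\C[[y]]/I'$. These manifolds carry $H_2(X)$, so the class $o$ of \eqref{obstruction} vanishes. Hence $I'=I$, and the entries of $e$ generate $I$.

Write $\Phi\circ\psi=e^TUe$, with $U$ an algebraic matrix. By Taylor's formula, for a square matrix $B$,
\[
\Phi(\psi+Be)=e^T\bigl(U+B+B^TH(\psi,Be)B\bigr)e.
\]
Here $H$ is algebraic, and $H(0,0)=0$ because $\Phi$ vanishes to third order. The implicit function theorem gives an algebraic $B(y)$ for which the matrix in parentheses is zero. Put $\psi'=\psi+Be$.

Then $\Phi\circ\psi'=0$ and $\psi'\equiv\psi$ modulo $I$. Also $(\nabla\Phi)\circ\psi'\equiv e$ modulo $\m I$, so its entries still generate $I$. Since $I\subset\m^2$, the image of $\psi'$ is the graph of an algebraic map $\phi$ with the same linear part as $\phi^0$. This proves (a) and (b).

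It also shows that $\mathcal J$ contains every function whose composition with $\psi$ lies in $I$. Take $\Lambda$ to be the expression for $\pm c(\rho(\lambda_q))$ in the chart of $E(S)$. Its leading term is given by Claim \ref{words}, and (c) follows.
\end{proof}

\section{Robust ports}\label{robust section}

\subsection{Passing to positive characteristic}

Choose a finite set $\mathcal G\subset SL_2(\C)$ such that $\Ad\mathcal G$ spans $\operatorname{End}\g$. This is possible since $\g$ is irreducible. The part of $\Lambda$ that is linear in each of its three arguments is, up to sign,
\[
\tau(v_1,v_2,v_3)=[v_1,[v_2,v_3]]+[v_2,[v_1,v_3]],
\]
which is not identically zero.

Apply Claim \ref{piece} to every piece, every set $S$ that is a single port or is as in Claim \ref{words}, and all choices of $g_p\in\mathcal G$. The potentials, the maps $\phi$, the series $\Lambda$ and the coefficients of the memberships in (c) form a finite collection of algebraic series. By Eisenstein's theorem, all their Taylor coefficients lie in a finitely generated subring of $\C$.

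Enlarge this ring so that $\Ad\mathcal G$ is defined and spans over it, and so that some coefficient of $\tau$ is a unit. Reducing modulo a maximal ideal, we obtain all the same data and identities over a field $\Bbbk$ of characteristic $\ell>0$. We work over $\Bbbk$ from now on.

For a filled cut with variables $z$ and potential $f$, let
\[
C=\Bbbk[z]/(z_1^\ell,z_2^\ell,\dots)\otimes\textstyle\bigwedge(dz_1,dz_2,\dots),
\]
with differential $df\wedge(\cdot)$. \emph{Cycles} and \emph{boundaries} refer to this differential, and they are unaffected by the sign of $f$. The exterior derivative $d$ is also defined on $C$. The coefficient of $\prod z_\alpha^{\ell-1}dz_\alpha$ in a wedge product is a perfect pairing on $C$. Under this pairing, the cycles and the boundaries are each other's annihilators.

Give $dz_\alpha$ the weight of $z_\alpha$. For a port $p$ of the cut, let $\kappa_p=\prod y^{\ell-1}dy$, the product over its $y$-variables in $C$. No other monomial of $C$ has the weight of $\kappa_p$. Let $C^+_p$ be the span of the monomials of greater weight. The top monomial of $C$ is $\pm\kappa_p\wedge\kappa_{\bar p}$, so
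\begin{equation}\label{annihilator}
C_p^+=(\Bbbk\kappa_{\bar p}+C^+_{\bar p})^\perp.
\end{equation}

Now take $W$, $S$ and $\phi$ as in Claim \ref{piece}. The tensor product of the complexes of the $\Sigma_p(\gamma_p)$ has differential $d\Phi\wedge(\cdot)$. The substitution $x=\phi(y)$ is defined on it, because $\phi_x^\ell$ lies in the ideal generated by the $\ell$th powers of the $y$-variables. Let $\int\omega$ be the coefficient of $\kappa=\bigwedge_p\kappa_p$ in the result of making this substitution in $\omega$. This functional has two properties.
\begin{enumerate}
\item[(I1)] $\int$ vanishes on boundaries, and on products of an element of $\mathcal J$ with a cycle.
\item[(I2)] $\int\kappa=1$, and $\int$ vanishes on every other monomial of weight at least $\wt\kappa$.
\end{enumerate}
Property (I1) follows from (b) and the identity $(\partial_\alpha\Phi)\,\omega=d\Phi\wedge\iota_\alpha\omega$ for a cycle $\omega$, where $\iota_\alpha$ denotes contraction. Property (I2) follows from (a), since the substitution strictly raises the weight of any monomial containing an $x$ or a $dx$.

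\begin{claim}\label{caps}
For every port $q$, the complex of $\Sigma_q(m_q)$ has a cycle $\omega_q\in\kappa_q+C_q^+$.
\end{claim}

\begin{proof}
For $\omega\in\kappa_q+C_q^+$, define the \emph{defect} to be the least weight of a monomial of $df\wedge\omega$, minus $\wt\kappa_q$. It is positive, and it is infinite when $\omega$ is a cycle. For each $q$ choose $\omega_q$ with the largest possible defect. Suppose that the smallest of these defects is a finite number $D$, attained at the port $\bar p$.

Use the piece of $p$, with $S=\{p\}$. On the complex of $\Sigma_p(\lambda_p)=\Sigma_{\bar p}(m_{\bar p})$ consider the functional
\[
\psi(\eta)=\int\eta\wedge\bigwedge_{q\ne p}\omega_q.
\]
By (I2), it vanishes on $C^+_p$ and is $\pm1$ on $\kappa_p$. So up to sign it is the pairing with some $\omega'\in\kappa_{\bar p}+C^+_{\bar p}$.

Let $\eta$ be a monomial of weight at least $\wt\kappa_p-D$. By (I1), $\psi(df\wedge\eta)$ is a signed sum of integrals in which the differential is applied to one of the $\omega_q$ instead. Every monomial in these integrals has weight at least $\wt\kappa$ and differs from $\kappa$. So the sum vanishes by (I2). Thus $df\wedge\omega'$ pairs to zero with all such $\eta$, which means that $\omega'$ has defect greater than $D$. This contradicts the choice of $\omega_{\bar p}$.
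\end{proof}

\subsection{The definition}

Write $\simeq$ for equality modulo boundaries.

\begin{definition}
A port $p$ is \emph{robust} if there are a cycle $\xi$ in the complex of $\Sigma_p(\lambda_p)$, a nonzero vector $X\in\Bbbk^3$, and forms $\xi^\alpha\in X^\alpha\kappa_p+C_p^+$ such that
\[
u_p^\alpha\,\xi\simeq\xi^\alpha,\qquad u_p^\alpha u_p^\beta\,\xi\simeq0\qquad\text{for all }\alpha,\beta.
\]
\end{definition}

The forms $\xi^\alpha$ are automatically cycles. We will also use the following dual criterion.

\begin{claim}\label{dual}
The port $p$ is robust if there are a functional $\psi$ on the complex of $\Sigma_p(\lambda_p)$ and a vector $X\neq0$ such that:
\begin{enumerate}
\item $\psi$ vanishes on boundaries, and $\psi(u_p^\alpha u_p^\beta\eta)=0$ for every cycle $\eta$;
\item $\psi(u_p^\alpha\eta)=tX^\alpha$ for every $t\in\Bbbk$ and every cycle $\eta\in t\kappa_{\bar p}+C_{\bar p}^+$.
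\end{enumerate}
\end{claim}

\begin{proof}
Write $\psi$ as the pairing with a form $\xi$. By (1), $\xi$ is a cycle and $u_p^\alpha u_p^\beta\xi$ is a boundary. By (2), after a possible change in the sign of $X$, the form $u_p^\alpha\xi-X^\alpha\kappa_p$ annihilates the cycles in $\Bbbk\kappa_{\bar p}+C_{\bar p}^+$. By \eqref{annihilator}, it is the sum of a boundary and an element of $C_p^+$.
\end{proof}

\subsection{Proof of Proposition \ref{robust}}

\emph{Property (R1).} Use the notation of Claim \ref{pair}, and label the ports so that $\lambda_p=a$. Then $u_p=\pm s$ and $u_{\bar p}=\pm\nabla_sf(z,0)$. The variables $s$ are $x$-variables for $\bar p$, so $\kappa_{\bar p}$ is the same monomial for both fillings. In the complex of $\Sigma(a)$ consider the forms
\begin{equation}\label{combination}
\sum_\alpha s_\alpha w_\alpha+\sum_{\alpha,\beta}s_\alpha s_\beta w_{\alpha\beta},
\end{equation}
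where all $w_\alpha$ and $w_{\alpha\beta}$ are cycles, and $w_\alpha\in t_\alpha\kappa_{\bar p}+C^+_{\bar p}$ for some $t\in\Bbbk^3$.

Suppose first that such a form is a boundary only when $t=0$. Then sending \eqref{combination} to $t_1$ and boundaries to zero defines a linear functional on their span. Extend it to the whole complex. By Claim \ref{dual}, $p$ is robust.

Otherwise some form \eqref{combination} with $t\neq0$ equals $df\wedge v$. Put $w'_\alpha=w_\alpha+\sum_\beta s_\beta w_{\alpha\beta}$. Applying $d$ gives
\begin{equation}\label{derivative}
\sum_\alpha ds_\alpha\wedge w'_\alpha+\sum_\alpha s_\alpha\,dw'_\alpha=-df\wedge dv.
\end{equation}
Let a vertical bar denote restriction of forms to $s=0$, which takes values in the complex of $\Sigma(b)$. Put $\xi=-dv|$. Restricting \eqref{derivative} shows that $\xi$ is a cycle. Contracting \eqref{derivative} with $\partial/\partial s_\alpha$ and then restricting gives
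\[
\frac{\partial f}{\partial s_\alpha}(z,0)\,\xi\ \simeq\ w_\alpha|\ \in\ t_\alpha\kappa_{\bar p}+C_{\bar p}^+.
\]
The same operation applied to $df\wedge w_\alpha=0$ gives $\frac{\partial f}{\partial s_\beta}(z,0)\,w_\alpha|\simeq0$. So $\bar p$ is robust.

\smallskip
\emph{Property (R2).} Suppose that $p$ is robust, with data $\xi,X$, and that $m_p$ is null-homotopic in its piece. Take $S=\{p\}$, and use the cycles $\omega_q$ of Claim \ref{caps} at the other ports. By Claim \ref{piece}(c), (I1) and (I2),
\[
0=\int u_p^\alpha\xi\wedge\bigwedge_{q\neq p}\omega_q=\int\xi^\alpha\wedge\bigwedge_{q\ne p}\omega_q=\pm X^\alpha
\]
for every $\alpha$. This contradicts $X\neq0$.

\smallskip
\emph{Property (R3).} Let $\xi_i,X_i$ be the data for the robust ports $p_i$, $i=1,2,3$. The vectors $\Ad(\mathcal G)X_i$ span $\Bbbk^3$. So we can choose $g_{p_i}\in\mathcal G$ with
\[
X=\tau(\Ad g_{p_1}X_1,\Ad g_{p_2}X_2,\Ad g_{p_3}X_3)\neq0.
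\]
Use the integral belonging to this choice. On the complex of $\Sigma_q(m_q)=\Sigma_{\bar q}(\lambda_{\bar q})$ define
\[
\psi(\eta)=\int\eta\wedge\xi_1\wedge\xi_2\wedge\xi_3\wedge\bigwedge_{q'\notin S\cup\{q\}}\omega_{q'}.
\]
This functional vanishes on boundaries, by (I1).

Let $\eta$ be a cycle. By Claim \ref{piece}(c) and (I1), in computing $\psi(u_{\bar q}^\alpha\eta)$ we may replace $u_{\bar q}$ by $\Lambda$. A monomial with two factors from the same $u_{p_i}$ turns $\xi_i$ into a boundary, and so contributes zero. Only the trilinear part $\pm\tau$ of $\Lambda$ remains. In it we may replace each $u^\beta_{p_i}\xi_i$ by $\xi_i^\beta$. For $\eta\in t\kappa_q+C_q^+$, property (I2) then gives
\[
\psi(u_{\bar q}^\alpha\eta)=\pm tX^\alpha,
\]
with a sign independent of $\alpha$ and $\eta$.

Similarly $\psi(u_{\bar q}^\alpha u_{\bar q}^\beta\eta)=0$ for every cycle $\eta$, because each monomial of $\Lambda^\alpha\Lambda^\beta$ has two factors from the same port. By Claim \ref{dual}, $\bar q$ is robust. This completes the proof of Proposition \ref{robust}, and hence of Theorem \ref{main}. \qed

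\end{document}
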